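\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rk}{rk}

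\title{Constructibility and computability of the degree of irrationality of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the degree of irrationality of any smooth complex projective surface is attained by a net of curves whose degree is bounded by a computable function of two numbers: the degree of the surface and the discriminant of its N\'eron--Severi lattice. This has two main consequences. In every family of surfaces, irrationality loci are constructible away from the Noether--Lefschetz locus. Moreover, there is an algorithm that computes the degree of irrationality of a surface from its equations and its N\'eron--Severi lattice.
\end{abstract}

\maketitle

\section{Introduction}

The gonality of a curve can be found by a finite computation, because the pencils of a given degree form a bounded family. For the same reason, gonality is a constructible function in families. Its analogue for a surface $S$ is the degree of irrationality $\irr(S)$, the smallest degree of a dominant rational map $S \dra \P^2$. Here base points destroy boundedness: a map of small degree may be given by a net of curves of arbitrarily large degree. Castelnuovo's criterion decides whether $\irr(S)=1$, but no general criterion has been available in higher degree. Exact values are known for special classes, such as hypersurfaces of large degree \cite{BDELU17} and abelian surfaces \cite{HJY26}; see \cite{CM25} for a survey.

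Bejleri, Chen, Church and DeVleming \cite{BCCD26} recently showed that this difficulty is genuine. They found smooth families of surfaces in which $\irr$ drops on a dense countable union of proper subvarieties. So the degree of the curves needed to attain $\irr(S)$ cannot be bounded in terms of $\deg S$. In their examples the drop is caused by new divisor classes. Our main result says that, for every surface and in every degree, one more integer accounts for all of the unboundedness. Let $\Num(S)$ be the N\'eron--Severi group modulo torsion, and put
\[ \delta(S) = |\disc \Num(S)|. \]

\begin{theorem}\label{thm:main}
There is a computable function $c(e,\delta)$ with the following property. Let $S \subset \P^n$ be a smooth complex projective surface with $\deg S \le e$ and $\delta(S) \le \delta$. Then there is a map $S \dra \P^2$ of degree $\irr(S)$ that is defined by a net of curves of degree at most $c(e,\delta)$.
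\end{theorem}

\noindent The theorem produces one minimal map of bounded complexity, and it does not bound all of them. The function $c$ given by the proof is far too large for practical use.

The first consequence is a converse to the construction of \cite{BCCD26}. By the Noether--Lefschetz locus of a family we mean the set of points where the Picard number exceeds its minimum.

\begin{corollary}\label{cor:constructible}
Let $\Sc \to T$ be a smooth projective family of surfaces over an irreducible complex variety. Then $t \mapsto \irr(\Sc_t)$ agrees, outside the Noether--Lefschetz locus, with a constructible function on $T$. In particular:
\begin{enumerate}
\item if the Picard number is constant, for instance if $p_g=0$, then all irrationality loci $\{t : \irr(\Sc_t)=d\}$ are constructible;
\item if the family is defined over $\overline{\Q}$, then the very general value of $\irr(\Sc_t)$ is attained on a Zariski dense subset of $T(\overline{\Q})$.
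\end{enumerate}
\end{corollary}

The second consequence is a substitute for Castelnuovo's criterion in all degrees.

\begin{corollary}\label{cor:algorithm}
There is an algorithm that takes the equations of a smooth projective surface $S$ over a finitely generated subfield of $\C$, together with an upper bound for $\delta(S_\C)$, and returns $\irr(S_\C)$. The equations alone suffice for every surface that satisfies the Tate conjecture for divisors. In particular, they suffice for all K3 surfaces and all surfaces with $p_g=0$.
\end{corollary}

To prove Theorem~\ref{thm:main}, we factor a minimal map into \emph{primitive} maps, meaning maps whose field extension has no intermediate field. The intermediate surfaces can have any Kodaira dimension. We show that a primitive map either has a Galois closure of bounded canonical volume, or sends a pencil of bounded genus to a ruling (Theorem~\ref{thm:galois}). In the absence of such a pencil, an automorphism of the source makes the map bounded. In the presence of one, this can fail. We then replace the map by a different one, using an effective theorem of Mordell--Lang type for the pencils on the generic fiber (Proposition~\ref{prop:gonality}).

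Several ideas in the proof have earlier sources. Kulikov \cite{Kul99} applied the Hodge index theorem to fiber products of generic covers of the plane. For maps of degree three from abelian surfaces, Martin \cite{Mar22} studied the class of the residual correspondence, and Huang--Jiang--Yang \cite{HJY26} combined this with the Hodge index theorem on the Galois closure. Faenzi--Polizzi--Vall\`es \cite{FPV19} proved that general triple planes with $p_g=q=0$ form finitely many families. Our use of automorphisms follows the finiteness theorems of Sterk \cite{Ste85} and Narasimhan--Nori \cite{NN81}. The differential method in \S\ref{sec:gonality} goes back to Manin \cite{Man63} and Buium \cite{Bui92}, and its Gauss map step is adapted from Pillay--Ziegler \cite{PZ03}.

\subsection*{Outline} We fix conventions on boundedness, lattices and Galois closures in \S\ref{sec:prelim}. The volume of the Galois closure is bounded in \S\ref{sec:galois}. In \S\ref{sec:aut} we move divisor classes into a bounded range by automorphisms, and in \S\ref{sec:gonality} we treat gonality over a function field. Theorem~\ref{thm:main} and its corollaries are proved in \S\ref{sec:proof}.

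\section{Preliminaries}\label{sec:prelim}

The ground field is $\C$. We use the classification of surfaces freely \cite{BHPV04}. Recall that a birational self-map of a minimal surface with $\kappa \ge 0$ is an automorphism.

\subsection{Bounded objects}

Our statements involve a few integer parameters, such as $e$, $\delta$ and the degree of a map.

\begin{definition}
A number is \emph{bounded} if its absolute value is at most a computable function of the parameters. A variety, divisor or rational map is \emph{bounded} if it can be described by a bounded number of polynomials of bounded degree in a bounded number of variables. The complex coefficients are unrestricted.
\end{definition}

Subvarieties of bounded degree in a bounded projective variety are bounded. So are images, fibers and compositions of bounded maps. A pencil of irreducible curves of bounded degree on a bounded smooth surface is bounded: either it is linear, or its base is birational to a component of the Chow variety.

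\begin{lemma}\label{lem:uniformity}
Let $T$ and $T_1 \subset T_2 \subset \cdots$ be constructible subsets of $\C^n$, defined over $\Q$ and listed by an algorithm. If $T \subset \bigcup T_m$, then $T \subset T_m$ for some $m$, and such an $m$ can be computed.
\end{lemma}

\begin{proof}
Some $T_m$ contains a $\Q$-generic point of each component of the closure of $T$, so the first claim follows by Noetherian induction. Each inclusion $T \subset T_m$ can be tested by elimination theory.
\end{proof}

We call the following use of the lemma \emph{uniformity}. Suppose that $T$ parametrizes some bounded objects, and that \emph{every} one of them carries an auxiliary structure. Suppose also that this structure can be certified by finitely many polynomials and rational numbers subject to algebraic conditions. The set $T_m$ on which there is a certificate of size at most $m$ is constructible by Chevalley's theorem. Hence the structure can be chosen to be bounded.

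For example, a bounded surface has a bounded resolution and a bounded minimal model. If it has Kodaira dimension one, then its elliptic fibration and the components of the singular fibers are bounded. Uniformity does not apply directly to maps $S \dra \P^2$ of given degree, since the set on which they exist need not be constructible.

\subsection{Lattices}

Let $U$ be a real divisor class on a smooth projective surface with $U^2>0$. By the Hodge index theorem,
\[ \|x\|_U^2 = \frac{2(x\cdot U)^2}{U^2} - x^2 \]
defines a Euclidean norm on divisor classes, and $|x \cdot y| \le \|x\|_U\|y\|_U$. In particular,
\begin{equation}\label{eq:hodge}
|x\cdot y| \le \frac{2\,|x\cdot U|\,|y\cdot U|}{U^2} \qquad \text{whenever } x^2, y^2 \ge 0.
\end{equation}

We need two facts on nondegenerate integral lattices $\Lambda$. First, by Hermite reduction, a lattice of bounded rank and discriminant has a basis with bounded Gram matrix \cite[Chapter 9]{Cas78}. Second, if $\Lambda' \subset \Lambda$ is nondegenerate and $m\Lambda \subset \Lambda' \oplus \Lambda'^{\perp}$ for some $m>0$, then
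\begin{equation}\label{eq:disc}
|\disc \Lambda'| \cdot |\disc \Lambda'^{\perp}| \le m^{2\rk \Lambda}\, |\disc \Lambda|.
\end{equation}
One can always take $m = |\disc \Lambda'|$.

Let $T(S)$ be the orthogonal complement of $\Num(S)$ in the unimodular lattice $H^2(S,\Z)/\mathrm{torsion}$. Then $\delta(S) = |\disc T(S)|$, so $\delta$ is a birational invariant.

\begin{lemma}\label{lem:lattice}
Let $S$ be a bounded smooth surface with hyperplane class $L$, and assume that $\delta(S)$ is bounded. Measure classes by $\|\cdot\|_L$.
\begin{enumerate}
\item The lattice $\Num(S)$ has a basis of bounded norm.
\item A divisor of bounded norm is linearly equivalent to a bounded divisor.
\item If $S \dra Y$ is a dominant map of bounded degree $d$ to a smooth surface, then $\delta(Y)$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Hermite reduction to the positive definite integral form $L^2\,\|\cdot\|_L^2$. For (2), if $D$ has bounded norm, then Riemann--Roch shows that $|D+kL|$ is nonempty for a bounded $k$. Its members have bounded degree. For (3), resolve the map to a morphism $f$. For $x \in T(S)$ we have $dx = f^*f_*x + (dx - f^*f_*x)$, and the second term is orthogonal to $f^*T(Y)$. Now apply \eqref{eq:disc} to $f^*T(Y) \subset T(S)$.
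\end{proof}

\subsection{Galois closures}\label{subsec:galois}

Let $\phi \colon S \dra Y$ be a primitive map of surfaces of degree $d \ge 2$, where $S$ is minimal and $\kappa(S) \ge 0$. Let $G$ be the group of the Galois closure of $\C(S)/\C(Y)$. It acts faithfully and primitively on the $d$ embeddings of $\C(S)$ in the Galois closure over $\C(Y)$, which we label $1,\dots,d$. Let $G_i$ be the stabilizer of $i$, and put $\nu = |G_i| \le (d-1)!$.

An \emph{equivariant model} is a smooth projective model $Z$ of the Galois closure on which $G$ acts by automorphisms. The minimal model $Z_0$ is equivariant, and every other model maps to it. For a curve $D \subset Z$, the subgroup $I_D \subset G$ fixing $D$ pointwise is cyclic and acts faithfully on the conormal bundle of $D$. We write
\[ e_D = |I_D|, \qquad e_{D,i} = |I_D \cap G_i|. \]

\section{The volume of the Galois closure}\label{sec:galois}

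In this section we prove the following estimate, in the notation of \S\ref{subsec:galois}. Nothing is assumed about the singularities of the branch curve.

\begin{theorem}\label{thm:galois}
There is a computable constant $C=C(d)$ such that, if $Z_0$ is of general type, then one of the following holds:
\begin{enumerate}
\item $K_{Z_0}^2 \le C\,(1 + p_g(S) + K_S^2)$;
\item $Y$ has a pencil of rational curves such that each component of the preimage in $S$ of a general member has geometric genus at most $C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\epsilon>0$ be a rational number depending only on $d$, to be chosen in Step 6. We write $a \ll b$ if $a \le C'b$ for a computable constant $C'$ that depends on $d$ but \emph{not} on $\epsilon$. The class $H = \epsilon K_{Z_0}$ descends to a nef and big $\Q$-divisor class on $Z_0/G$. We also write $H$ for its pullback to any surface over $Z_0/G$.

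\smallskip
\textbf{Step 1:} Suppose that $K_{Y'}+H$ is not pseudoeffective on some resolution $Y'$ of $Z_0/G$. Successively contract $(-1)$-curves on which $K+H$ is negative. The pushforward of $H$ stays nef, and $K+H$ never becomes nef. By the cone theorem, we reach either $\P^2$ or a ruled surface, with $K+H$ negative on the lines or on the rulings. Hence $Y'$ has a pencil of rational curves $\ell$ with $H \cdot \ell < 3$.

A component $\Gamma \subset Z_0$ of the preimage of a general $\ell$ satisfies $K_{Z_0}\cdot \Gamma \le 3|G|/\epsilon$. The Hodge index theorem gives $\Gamma^2 \le (K_{Z_0}\cdot\Gamma)^2$. So the genus of $\Gamma$ is bounded in terms of $d$, and (2) holds. From now on we assume that $K_{Y'}+H$ is pseudoeffective on every resolution $Y'$.

\smallskip
\textbf{Step 2:} We construct $d$ nef classes permuted by $G$. Let $X'$ be a resolution of $Z_0/G_1$; it is birational to $S$. Contracting $(-1)$-curves on which $K+H$ is negative gives a morphism $X' \to X$ to a smooth surface on which
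\[ P = K_X + M \]
is nef, where $M$ is the nef and big pushforward of $H$. Since $K_X$ is pseudoeffective,
\begin{equation}\label{eq:MP}
0 < M^2 \le M\cdot P \le P^2.
\end{equation}
It follows that $-K_X^2 = 2M\cdot P - P^2 - M^2 \le P^2$. By Noether's formula, the sum $\beta$ of the Betti numbers of $X$ satisfies
\begin{equation}\label{eq:betti}
\beta = 12\chi(\Oc_X) - K_X^2 + 8q(X) \le 12(1+p_g(S)) + P^2.
\end{equation}

Choose an equivariant model $Z$ on which the $d$ maps to $X'$ are morphisms, and let $\pi_i \colon Z \to X$ be the resulting maps of degree $\nu$. After blowing up $Z$ equivariantly, we may assume that for $i \ne j$ the scheme-theoretic preimage of the diagonal under $(\pi_i,\pi_j)\colon Z \to X \times X$ is an effective Cartier divisor $E_{ij}$. Put
\[ P_i = \pi_i^*P, \qquad Q = P_1+\dots+P_d, \qquad p = P_i^2 = \nu P^2. \]

Let $K' = K_Z - \sum_D (e_D-1)D$ be the pullback of $K_{Z/G}$. Pushing forward from a resolution of $Z/G$ and using Step 1, we see that $K'+H$ is pseudoeffective. Let $R_i = \sum_D (e_D - e_{D,i})D$, so that $K'+R_i$ is the pullback of $K_{Z/G_i}$. The map $\pi_i$ factors through birational morphisms $Z/G_i \to X' \to X$. Since $X'$ is smooth, and by the construction of $X$, we get
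\begin{equation}\label{eq:zariski}
K' + H + R_i \equiv P_i + N_i,
\end{equation}
where $N_i$ is effective and contracted by $\pi_i$. Intersecting with $P_i$ gives
\begin{equation}\label{eq:small}
(K'+H)\cdot P_i \le p \qquad\text{and}\qquad R_i \cdot P_i \le p.
\end{equation}

\smallskip
\textbf{Step 3:} We claim that
\begin{equation}\label{eq:EP}
E_{ij}\cdot P_i \le p.
\end{equation}
By \eqref{eq:small}, it is enough to show that a component $D$ of $E_{ij}$ not contracted by $\pi_i$ has multiplicity at most $e_D - e_{D,i}$.

Write $\pi_j = \pi_i \circ g$ with $g \in G$, and note that $\pi_i|_D = \pi_j|_D$. The group $G_i$ is transitive on the curves dominating $\pi_i(D)$, and the stabilizer of $D$ in $G_i$ induces every automorphism of $D$ over $\pi_i(D)$. After multiplying $g$ by an element of $G_i$, we may therefore assume $g \in I_D$. As $g \notin G_i$, the integer $e_{D,i}$ is a proper divisor of $e_D$. Moreover, $g$ acts on the conormal bundle of $D$ by a root of unity $\zeta$ with $\zeta^{e_{D,i}} \ne 1$.

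If $u$ is a local equation of $\pi_i(D)$, then $\pi_i^*u$ vanishes along $D$ to order $e_{D,i}$, and $g$ multiplies its leading term by $\zeta^{e_{D,i}}$. So $\pi_j^*u - \pi_i^*u$ vanishes to order exactly $e_{D,i} \le e_D - e_{D,i}$. This function lies in the ideal of $E_{ij}$, which proves the claim.

\smallskip
\textbf{Step 4:} Next we bound $-E_{ij}^2$. Let $\theta = \pi_{i*}\pi_j^*$, acting on $H^*(X,\C)$. We compute the degree of $(\pi_i,\pi_j)^*[\Delta_X]$ in two ways, by the excess intersection formula \cite[Proposition 6.1]{Ful98} and by the Lefschetz formula. This gives
\begin{equation}\label{eq:lefschetz}
-\pi_i^*K_X \cdot E_{ij} - E_{ij}^2 = \sum_k (-1)^k \operatorname{tr}\big(\theta \mid H^k(X,\C)\big).
\end{equation}
Pullback by $\pi_i$ identifies $H^{k,0}(X)$ with $H^{k,0}(Z)^{G_i}$, and identifies $\theta$ with the restriction of a sum of $\nu$ elements of $G$. So the eigenvalues of $\theta$ there have absolute value at most $\nu$. By conjugation and Poincar\'e duality, the same holds on every Hodge summand other than $H^{1,1}$.

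Complete $P$ to an orthogonal basis of $H^{1,1}(X,\R)$ by classes $x_a$ with $x_a^2=-1$. The class $\pi_i^*x_a - \pi_j^*x_a$ is orthogonal to the $G$-invariant class $Q$, so its square is at most $0$. That is, $-\pi_i^*x_a\cdot\pi_j^*x_a \le \nu$. Therefore
\[ \operatorname{tr}(\theta \mid H^{1,1}) = \frac{P_i\cdot P_j}{P^2} - \sum_a \pi_i^*x_a\cdot \pi_j^*x_a \le \frac{\nu Q^2}{p} + \nu h^{1,1}(X). \]
Since $M$ is nef, \eqref{eq:EP} gives $\pi_i^*K_X\cdot E_{ij} \le p$. Now \eqref{eq:lefschetz} and \eqref{eq:betti} yield
\begin{equation}\label{eq:E2}
-E_{ij}^2 \le p + \nu\beta + \nu Q^2/p \ll 1 + p_g(S) + p + Q^2/p.
\end{equation}

\smallskip
\textbf{Step 5:} Here we use primitivity. The differences $P_k - P_l$ lie in the negative definite space $Q^\perp$, where they have length $(2P_k\cdot P_l - 2p)^{1/2}$. For any $i \ne j$, the graph on $\{1,\dots,d\}$ whose edges are the $G$-translates of $\{i,j\}$ is connected, because its connected components form a system of blocks. The triangle inequality then gives $P_k\cdot P_l \le d^2\,P_i\cdot P_j$ for all $k,l$.

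Hence $U = P_i+P_j$ satisfies $Q^2 \ll U^2$. As $Q\cdot U \le Q^2$, we get $\|Q\|_U^2 \ll Q^2$. Assume now that $p \ge 1+p_g(S)$. We have $U^2 \ge 2p$ and $0 \le E_{ij}\cdot U \le 2p$, so \eqref{eq:E2} gives $\|E_{ij}\|_U^2 \ll p + Q^2/p$. Therefore
\begin{equation}\label{eq:r}
r := \sum_{i\ne j} E_{ij}\cdot Q \ll \sqrt{pQ^2} + Q^2/\sqrt{p}.
\end{equation}

Every curve $D$ with $e_D>1$ lies in some $E_{ij}$, since $G$ acts faithfully on $\{1,\dots,d\}$. Thus $R_i\cdot Q \ll r$ and $(K_Z - K')\cdot Q \ll r$. Also $K'\cdot Q \le (K'+H)\cdot Q \le dp$ by \eqref{eq:small}. Intersecting \eqref{eq:zariski} with $Q$ and summing over $i$, we conclude that
\[ Q^2 \ll p + r \qquad\text{and}\qquad K_Z\cdot Q \ll p+r. \]
If $p$ is large in terms of $d$, then the term $Q^2/\sqrt p$ from \eqref{eq:r} can be absorbed into the left side of the first inequality. This gives $Q^2 \ll p$, and then $r \ll p$. So there are constants $C_1, C_2$, independent of $\epsilon$, such that
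\begin{equation}\label{eq:key}
p \le C_1(1+p_g(S)) \qquad\text{or}\qquad K_Z\cdot Q \le C_2\,p.
\end{equation}

\smallskip
\textbf{Step 6:} Take $C_2$ to be a positive integer and put $\epsilon = 1/(4C_2)$. We have
\[ P^2 = K_X^2 + 2M\cdot P - M^2 \le K_S^2 + 2M\cdot P. \]
Since $K_Z$ exceeds the pullback of $K_{Z_0}$ by an effective divisor,
\[ \nu\, M\cdot P = H\cdot P_i \le H\cdot Q \le \epsilon K_Z\cdot Q. \]
In the second case of \eqref{eq:key}, these inequalities give $p \le \nu K_S^2 + p/2$. So in both cases $p \ll 1+p_g(S)+K_S^2$. Finally, $\epsilon^2K_{Z_0}^2 \le \nu M^2 \le p$ by \eqref{eq:MP}, which proves (1).
\end{proof}

\section{Moving divisor classes by automorphisms}\label{sec:aut}

Theorem~\ref{thm:galois} does not refer to an embedding of $S$. The next result converts intrinsic bounds of this kind into bounds on degrees.

\begin{proposition}\label{prop:aut}
Let $S$ be a bounded minimal surface with hyperplane class $L$. Assume that $\kappa(S) \ge 0$, that $S$ is not an Enriques surface, and that $\delta(S)$ is bounded. Let $M \in \Num(S)$ be either
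\begin{enumerate}[label=(\alph*)]
\item a nef class with $M^2>0$ such that $M^2$ and $K_S\cdot M$ are bounded, or
\item the class of a fiber of a genus one fibration.
\end{enumerate}
Then $L \cdot g^*M$ is bounded for some $g \in \Aut(S)$.
\end{proposition}

\begin{proof}
If $\kappa(S)=2$, then (b) does not occur, and we apply \eqref{eq:hodge} with $U=K_S$.

Suppose that $\kappa(S)=1$. There is a unique genus one fibration, and it is bounded, so only (a) needs proof. Let $F$ be the fiber class. Since $K_S \equiv \frac{K_S\cdot L}{F \cdot L}F$, the positive integer $k = M\cdot F$ is bounded. Let $V \subset \Num(S)_\Q$ be spanned by the components of fibers. A divisor $D$ with $D\cdot F=0$ acts on the generic fiber by translation. This defines an automorphism of $S$ that changes $M$ by $\pm kD$ modulo $V$.

The class $M - \frac{k}{L\cdot F}L$ is orthogonal to $F$, and the lattice $F^\perp$ has a basis of bounded norm by Lemma~\ref{lem:lattice}. After a translation we may thus write $M = M_0+v$, with $M_0$ of bounded norm and $v \in V$. For each component $C$ of a fiber we have $0 \le M\cdot C \le k$, so $v \cdot C$ is bounded. The intersection form on $V/\Q F$ is negative definite by Zariski's lemma. Hence $v = v_0+bF$ with $v_0$ of bounded norm, by Cramer's rule. The equation $M^2 = (M_0+v_0)^2+2bk$ then bounds $b$.

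Suppose that $S$ is bielliptic. It has exactly two genus one fibrations. They are bounded, and their classes $F_1,F_2$ span $\Num(S)_\Q$. In case (a), the identity $2(M\cdot F_1)(M\cdot F_2) = M^2\,(F_1\cdot F_2)$ bounds the positive integers $M\cdot F_i$, and hence bounds $M$.

Finally, suppose that $S$ is a K3 or abelian surface. In case (a), put $x=M$. In case (b), the class $M$ is primitive, so there is $x \in \Num(S)$ with $0< x\cdot M \le \delta(S)$. Adding a multiple of $M$ to $x$, we arrange that $0<x^2\le 2\delta(S)$.

Let $\Gamma \subset O(\Num(S))$ be the finite index subgroup of isometries that have determinant one, preserve the positive cone, and act trivially on the discriminant group. It has finitely many orbits on the vectors of a given positive square, and representatives can be computed. Indeed, the possible pairs consisting of a lattice and such a vector can be listed, since the orthogonal complement of the vector is definite of bounded discriminant. The algorithms of Grunewald and Segal \cite{GS80} decide equivalence under an arithmetic group and compute generators for it. They determine which of the listed lattices are isometric to $\Num(S)$, and they give coset representatives for $\Gamma$.

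By Lemma~\ref{lem:lattice}, the pair $(\Num(S),L)$ belongs to a computable finite list. So $\gamma L\cdot x$ is bounded for some $\gamma \in \Gamma$. By \eqref{eq:hodge} with $U=x$, the number $\gamma L\cdot M$ is bounded as well. Extend $\gamma$ by the identity on $T(S)$ to a Hodge isometry of $H^2(S,\Z)$.

If $S$ is abelian, then a Hodge isometry of determinant one that preserves the positive cone comes from an automorphism \cite{Shi78}, and we are done. If $S$ is a K3 surface, reflect $\gamma L$ in $(-2)$-curves on which it is negative until it becomes nef. This does not increase its product with the nef class $M$. The resulting class is ample, because it is orthogonal to no class of square $-2$. By the Torelli theorem \cite[Chapter 7]{Huy16}, it is the image of $L$ under an automorphism.
\end{proof}

\section{Gonality over the function field of a curve}\label{sec:gonality}

The generic fiber of a fibered surface can carry infinitely many pencils of minimal degree, of unbounded height. The aim of this section is to find one of bounded height.

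\begin{proposition}\label{prop:gonality}
Let $X \to \Sigma$ be a bounded morphism from a smooth surface onto a smooth curve, with connected fibers of genus at least one. Assume that $\delta(X)$ and $d$ are bounded. If there is a rational map $X \dra \Sigma\times\P^1$ of degree $d$ over $\Sigma$, then there is a bounded dominant one of degree at most $d$.
\end{proposition}

Let $K=\C(\Sigma)$, let $C$ be the generic fiber, and let $J$ be its Jacobian. An object over $K$ is called bounded if it is given by a bounded number of polynomials of bounded degree whose coefficients are functions of bounded degree on $\Sigma$. Such objects move in bounded families over $\C$, so uniformity applies to them. Fix a bounded nonconstant $z \in K$ and put $\partial = d/dz$.

Let $E$ be the universal vector extension of $J$. We use the following standard properties; see \cite{MM74} and \cite[\S3 and Appendix]{BP10}, and \cite{Kat70} for the last assertion.
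\begin{enumerate}[label=(E\arabic*)]
\item $E$ is a commutative extension of $J$ by a vector group. In particular, $E(K)\to J(K)$ is surjective.
\item The derivation $\partial$ extends to a derivation $\partial_E$ of $\Oc_E$ compatible with the group law.
\item The induced connection $\nabla$ on the cotangent space $\Hc$ of $E$ at the origin is the Gauss--Manin connection on $H^1_{\mathrm{dR}}(J/K)$. It extends to a logarithmic connection on a vector bundle over $\Sigma$, whose residues have rational eigenvalues.
\end{enumerate}
By uniformity, $J$ and all of the data in (E1)--(E3) can be taken to be bounded, including the eigenvalues.

\begin{lemma}\label{lem:flat}
Every $\nabla$-stable $K$-subspace of $\Hc$ is bounded.
\end{lemma}

\begin{proof}
The subspace extends to a subbundle of the bundle in (E3), and this subbundle is preserved by the logarithmic connection. Its degree is minus the sum of the traces of its residues, which is bounded. So it gives a section of bounded degree of the associated Grassmann bundle over $\Sigma$.
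\end{proof}

\begin{lemma}\label{lem:coset}
Let $W\subset J$ be a bounded closed subset, and let $s_1,\dots,s_m \in J(K)$ be a bounded number of bounded points. Suppose that $s=\sum a_is_i$ lies in $W$, where the $a_i$ are arbitrary integers. Then there is an abelian subvariety $B\subset J$ over $K$ such that $s+B$ is a bounded subvariety of $W$.
\end{lemma}

\begin{proof}
For $x\in E(K)$, let $\lambda(x)$ be the invariant vector field on $E$ whose value at $x$ is the tangent vector $f\mapsto \partial(f(x)) - (\partial_Ef)(x)$. If $\tau_x$ denotes translation by $x$, then (E2) gives
\begin{equation}\label{eq:translate}
\partial_E\circ\tau_x^* = \tau_x^*\circ(\partial_E+\lambda(x)).
\end{equation}
In particular, $\lambda$ is additive. Choose bounded lifts $\tilde s_i\in E(K)$ of the $s_i$, and put
\[ \tilde s = \sum a_i\tilde s_i, \qquad \xi = \partial_E+\lambda(\tilde s) = \partial_E+\sum a_i\lambda(\tilde s_i). \]
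Although $\tilde s$ need not be bounded, the derivation $\xi$ is bounded, because the $a_i$ enter it only as complex coefficients. We have $(\xi f)(\tilde s) = \partial(f(\tilde s))$, so $\xi$ preserves the ideal of $\tilde s$. By \eqref{eq:translate}, translation identifies the induced connection on the cotangent space at $\tilde s$ with $(\Hc,\nabla)$.

Let $V$ be a bounded $K$-irreducible closed subvariety of the preimage of $W$ that contains $\tilde s$. Let $\Ic$ be its ideal sheaf. In each of the following cases we find a bounded proper closed subset of $V$ that contains $\tilde s$.
\begin{enumerate}
\item If $V$ is singular at $\tilde s$, take the singular locus.
\item If $\xi\Ic\not\subset\Ic$, take the zero set of the ideal $\Ic+\xi\Ic$.
\item Suppose that neither of these holds. Then the conormal space of $V$ at $\tilde s$ is a $\nabla$-stable subspace of $\Hc$, so it is bounded by Lemma~\ref{lem:flat}. Consider the Gauss map, which sends a smooth point of $V$ to its conormal space translated to the origin. If this map is nonconstant, take the closure of its fiber through $\tilde s$.
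\end{enumerate}
Replace $V$ by a component through $\tilde s$ of this subset, and repeat. After at most $\dim E$ steps we reach a bounded $V$ that is smooth at $\tilde s$ and has constant Gauss map.

This $V$ is geometrically irreducible, since it has a smooth $K$-point. A space of invariant vector fields of dimension $\dim V$ is tangent to $V$. In characteristic zero, it follows that the stabilizer of $V$ has dimension $\dim V$. So $V$ is the translate by $\tilde s$ of a connected subgroup of $E$, and its image in $J$ is the required coset.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gonality}]
Let $D$ be a divisor on $X$ whose restriction to $C$ has degree $d$ and moves in a pencil, and let $F$ be the fiber class. By Lemma~\ref{lem:lattice}, there are bounded divisors $D_1,\dots,D_m$ whose classes form a basis of $F^\perp\subset\Num(X)$. There is also a class of bounded norm and of degree $d$ on $F$. Hence
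\[ D\sim D_0+\sum a_iD_i \]
for a bounded divisor $D_0$ and some integers $a_i$. Let $s_i\in J(K)$ be the class of $D_i|_C$. Then $s=\sum a_is_i$ lies in the bounded closed set
\[ W = \{x\in J : h^0(C, D_0|_C+x)\ge 2\}. \]
Lemma~\ref{lem:coset} gives a bounded coset $s+B\subset W$. We will find a bounded $K$-point on it.

Let $|\cdot|$ be the N\'eron--Tate seminorm on $J(\overline K)\otimes\Q$, for a bounded symmetric embedding of $J$ by a multiple of the principal polarization. Since the doubling map is bounded, Tate's limit argument shows that $|\cdot|^2$ differs from the naive height by a bounded amount. Cutting $s+B$ by general hyperplanes with constant coefficients gives a point $y\in (s+B)(\overline K)$ with $|y|$ bounded.

The degree of $B$ is bounded, and hence so is the exponent $k$ of the polarization induced on $B$. Let $u\colon J\to B\subset J$ be the norm endomorphism of $B$ \cite[\S5.3]{BL04}. It is defined over $K$, is fixed by the Rosati involution, and restricts to multiplication by $k$ on $B$. Thus $u/k$ is an orthogonal projection for $|\cdot|$.

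Dividing the $a_i$ by $k$ with remainder, write $s=kx+w$ with $x,w\in J(K)$ and $|w|$ bounded. The point $s'=s-u(x)$ lies in $(s+B)(K)$. In $J(\overline K)\otimes\Q$ we have
\[ s' = (1-u/k)s+(u/k)w = (1-u/k)y+(u/k)w, \]
so $|s'|\le |y|+|w|$. Hence $s'$ is a bounded point of $W(K)$.

The Brauer group of $K$ vanishes by Tsen's theorem. So $D_0|_C+s'$ is the class of a line bundle on $C$ of degree $d$ with two independent sections. Their ratio is a nonconstant function of degree at most $d$ on $C$. By uniformity, applied to the bounded points of $W$, such a function can be chosen to be bounded.
\end{proof}

\section{Bounding a map of minimal degree}\label{sec:proof}

We now combine the previous three sections. Theorem~\ref{thm:main} will follow by induction from the next statement.

\begin{proposition}\label{prop:step}
Let $S$ be as in Proposition~\ref{prop:aut}, and let $\phi\colon S\dra Y$ be a primitive map of bounded degree $d\ge2$. Then there is a bounded dominant map of degree at most $d$ from $S$ to a surface birational to $Y$.
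\end{proposition}

We keep the notation of \S\ref{subsec:galois}. We are free to compose $\phi$ with an automorphism of $S$. We begin with two special cases.

\begin{lemma}\label{lem:invariant}
Proposition~\ref{prop:step} holds if there is a $G$-invariant nef class $A\in\Num(Z_0)$ with $A^2>0$ such that $A^2$ and $K_{Z_0}\cdot A$ are bounded.
\end{lemma}

\begin{proof}
Let $X$ be a resolution of $Z_0/G_1$, and let $\sigma\colon X\to S$ be the morphism to the minimal model. The norm of $A$ pulls back to an integral nef class $A_X$ on $X$, with $A_X^2=\nu A^2$ and $K_X\cdot A_X\le K_{Z_0}\cdot A$. Write $A_X=\sigma^*M-\sum h_jF_j$, where the $F_j$ are the total transforms of the exceptional curves of the successive blow-ups. Then $M$ is nef, $h_j\ge0$, and
\[ K_S\cdot M+\sum h_j=K_X\cdot A_X, \qquad M^2=A_X^2+\sum h_j^2. \]
So $M$ satisfies condition (a) of Proposition~\ref{prop:aut}, and we may assume that $L\cdot M$ is bounded.

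Let $Z$ be an equivariant model on which the $d$ maps to $S$ are morphisms, and let $L_1,\dots,L_d$ be the pullbacks of $L$. By invariance, $L_i\cdot A=L\cdot M$ for all $i$. Hence every $L_i\cdot L_j$ is bounded, by \eqref{eq:hodge} with $U=A$.

Now send a general point $x\in S$ to the Chow form of the finite set $\phi^{-1}(\phi(x))$. This map has degree $d$ onto a surface birational to $Y$. A hyperplane pulls back to $\sum L_j$ on $Z$, so the map is defined by curves on $S$ of degree $\frac1\nu L_1\cdot\sum L_j$. It is therefore bounded.
\end{proof}

\begin{lemma}\label{lem:ruling}
Proposition~\ref{prop:step} holds if $Y$ has a pencil of rational curves such that the components of the preimage of a general member have bounded geometric genus.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the base of the pencil and put $K=\C(\Sigma)$. By Tsen's theorem, $\C(Y)=K(x)$. If $K$ had a nontrivial finite extension $K'$ inside $\C(S)$, then primitivity would give $\C(S)=K'(x)$, and $S$ would be ruled. So the general member $F$ of the pencil $S\dra\Sigma$ is irreducible, of bounded geometric genus $\gamma\ge1$. If $m_j$ are its multiplicities at the base points, including infinitely near ones, then
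\[ F^2=\sum m_j^2, \qquad K_S\cdot F+\sum m_j=2\gamma-2. \]
If $\gamma=1$, then there are no base points, and $F$ satisfies condition (b) of Proposition~\ref{prop:aut}. If $\gamma\ge2$, then $K_S+F$ satisfies condition (a). In both cases we may assume that $L\cdot F$ is bounded. Resolving the pencil gives a bounded fibration $X\to\Sigma$ with $\delta(X)=\delta(S)$, to which Proposition~\ref{prop:gonality} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
We distinguish three cases according to $\kappa(Z_0)$.

\smallskip
\textbf{Case 1:} Suppose that $\kappa(Z_0)=2$. By Theorem~\ref{thm:galois}, either Lemma~\ref{lem:invariant} applies with $A=K_{Z_0}$, or Lemma~\ref{lem:ruling} applies.

\smallskip
\textbf{Case 2:} Suppose that $\kappa(Z_0)=0$. The lattice $\Lambda=H^2(Z_0,\Z)/\mathrm{torsion}$ is unimodular of rank at most $22$. By \eqref{eq:disc} with $m=|G|$, the discriminant of $\Lambda^G$ is bounded. We may take $Y$ to be smooth. The lattice $T(Z_0)^G$ contains the pullback of $T(Y)$ with finite index, so its discriminant is bounded by Lemma~\ref{lem:lattice}(3). Its orthogonal complement in $\Lambda^G$ is $\Num(Z_0)^G$, which therefore has bounded discriminant too.

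The lattice $\Num(Z_0)^G$ contains an ample class, and it belongs to a computable finite list. Hence it contains a class of bounded positive square in the positive cone. The orbit of this class under the group generated by reflections in $(-2)$-curves contains exactly one nef class $A$. Since $G$ normalizes that group and preserves the nef cone, $A$ is $G$-invariant. Now apply Lemma~\ref{lem:invariant}.

\smallskip
\textbf{Case 3:} Suppose that $\kappa(Z_0)=1$. The elliptic fibration $Z_0\to\Sigma_Z$ is $G$-equivariant. It induces pencils
\[ S\dra\Sigma=\Sigma_Z/G_1 \qquad\text{and}\qquad Y\dra\Sigma_Y=\Sigma_Z/G, \]
whose general members are images of genus one curves. If the members on $Y$ are rational, then Lemma~\ref{lem:ruling} applies. Otherwise both pencils have genus one. Then $S\to\Sigma$ is a morphism by adjunction, and by Proposition~\ref{prop:aut} we may assume that it is bounded.

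We claim that $Z_0$ is birational to $S\times_\Sigma\Sigma_Z$ and that $\Sigma_Z$ has bounded genus. By primitivity, the compositum $\C(Y)\C(\Sigma)$ equals $\C(S)$ or $\C(Y)$. In the first case, $S$ is birational to the base change of $Y$ along $\Sigma\to\Sigma_Y$. Then $\Sigma_Z$ is the Galois closure of this degree $d$ cover, and Riemann--Hurwitz bounds its genus. In the second case, $\Sigma=\Sigma_Y$, and on generic fibers $\phi$ is the quotient by a subgroup scheme of order $d$ of the Jacobian. It becomes Galois over the field of definition of the points of this subgroup. That field is unramified over $\Sigma$ away from the singular fibers, whose number is bounded. The claim follows.

So $Z_0$ and its fibration have a bounded model, although the action of $G$ on this model need not be bounded. Let $L_Z$ be the hyperplane class and $F$ the fiber class, and write $K_{Z_0}\equiv aF$. The class $A_0=\sum_{g\in G}g^*L_Z$ is invariant and ample, and both $a$ and $k=A_0\cdot F$ are bounded. Choose $m\in\Z$ such that $A_1=A_0+mF$ satisfies
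\[ ak<A_1^2\le ak+2k. \]
Since $\chi(\Oc_{Z_0})\ge0$ and $(K_{Z_0}-A_1)\cdot F<0$, Riemann--Roch shows that $A_1$ is effective.

The class $A_1$ is positive on the components of fibers. So an irreducible curve $C$ with $A_1\cdot C<0$ is a horizontal component of $A_1$. It has multiplicity at most $k$ and satisfies $C\cdot F\le k$, so $C^2\ge-2-ak$ by adjunction. Thus $A_1\cdot C\ge-k(2+ak)$. It follows that the invariant class $A=A_1+\lceil k(2+ak)\rceil F$ is nef, and Lemma~\ref{lem:invariant} applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The surface $S$ spans a linear space of dimension at most $e+1$, so it is bounded. A general projection shows that $\irr(S)\le e$. We prove the following statement by induction on an extra parameter $N$: if $S$ and $\delta(S)$ are bounded and $\irr(S)\le N$, then there is a bounded map $S\dra\P^2$ of degree $\irr(S)$.

Suppose that $S$ is ruled, which includes the case $N=1$. By uniformity there is a bounded birational map $S\dra\Sigma\times\P^1$. By a theorem of Heinzer and Moh, $\irr(S)=\gon(\Sigma)$; see \cite[\S1.1]{CM25}. A map $\Sigma\to\P^1$ of that degree is bounded, so we are done. Every Enriques surface has $\irr=2$ \cite[\S1.2]{CM25}, so uniformity settles this case as well.

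In all other cases, replace $S$ by its minimal model. Factor a map of degree $\irr(S)$ through a primitive map $\phi\colon S\dra Y$ of degree $d\ge2$. Then $d\cdot\irr(Y)\le\irr(S)$. Proposition~\ref{prop:step} gives a bounded map $S\dra Y'$ of degree at most $d$, with $Y'$ birational to $Y$. After a bounded resolution, $Y'$ is smooth, and $\delta(Y')$ is bounded by Lemma~\ref{lem:lattice}(3). Since $\irr(Y')\le N/2$, induction gives a bounded map $Y'\dra\P^2$ of degree $\irr(Y)$. The composition is bounded and has degree at most $\irr(S)$, hence exactly $\irr(S)$.
\end{proof}

To deduce the corollaries, let $\irr_c(S)$ be the least degree of a dominant map $S\dra\P^2$ defined by a net of curves of degree at most $c$, or $\infty$ if there is none. Such nets form a bounded family. By Chevalley's theorem, $\irr_c$ is constructible in projective families, and elimination theory computes it from the equations of $S$. Theorem~\ref{thm:main} says that $\irr(S)=\irr_{c(e,\delta)}(S)$ whenever $\deg S\le e$ and $\delta(S)\le\delta$.

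\begin{proof}[Proof of Corollary~\ref{cor:constructible}]
Specialization embeds $\Num$ of a very general fiber isometrically in $\Num(\Sc_t)$. Both lattices are primitive in $H^2(\Sc_t,\Z)/\mathrm{torsion}$, so they coincide when $t$ is outside the Noether--Lefschetz locus. Hence $\delta(\Sc_t)$ takes a single value $\delta$ there. If $e$ is the degree of the fibers in a relative projective embedding, then $\irr_{c(e,\delta)}(\Sc_t)$ is the required constructible function. This also proves (1).

The function is constant on a dense open set $U \subset T$, and its value there is the very general value of $\irr$. If the family is defined over $\overline\Q$, then so is $U$. By a theorem of Andr\'e \cite{And96} (see also \cite[Theorem 1.1]{MP12}), every dense open subset of $U$ over $\overline\Q$ has a $\overline\Q$-point outside the Noether--Lefschetz locus. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:algorithm}]
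Given a bound $\delta$, compute $c=c(\deg S,\delta)$ and then $\irr_c(S_\C)$. If $p_g=0$, then $\Num(S_\C)$ is unimodular, so we may take $\delta=1$. In general, Poonen, Testa and van Luijk \cite{PTvL15} give an algorithm that computes divisors generating the geometric N\'eron--Severi group. It terminates whenever the Tate conjecture for divisors holds for $S$, and in particular for K3 surfaces. The intersection numbers of these divisors determine $\delta(S_\C)$.
\end{proof}

\end{document}
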